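\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\fa}{\mathfrak a}\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}\newcommand{\fs}{\mathfrak s}\newcommand{\fz}{\mathfrak z}
\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}
\newcommand{\wh}{\widehat}\newcommand{\ot}{\otimes}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\id}{\mathrm{id}}\newcommand{\tw}{\mathrm{tw}}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\pr}{pr}
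\DeclareMathOperator{\Alt}{Alt}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}

\begin{document}

\title[Twisted Yangians and quantum affine symmetric pairs]{Twisted Yangians as Completions of Quantum Affine Symmetric Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a quantum symmetric pair coideal subalgebra of a quantum loop algebra becomes, after completion, a tensor product of twisted Yangians and Yangians. The result holds for all Satake diagrams of untwisted and twisted affine type, and the isomorphism matches the co-actions up to a twist. We deduce that affine $\imath$quantum groups degenerate to twisted Yangians in all types, and we reduce their representations of finite rank over $\CC[[\hbar]]$ to those of twisted Yangians and Yangians. We give examples for $\mathfrak{sl}_2$ and $\mathfrak{sl}_3$.
\end{abstract}

\maketitle

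\section{Introduction}

The Yangian $Y(\fg)$ of a simple complex Lie algebra $\fg$ and the quantum loop algebra of $\fg$ are the Hopf algebras behind the rational and the trigonometric solutions of the Yang--Baxter equation \cite{Dri85,Dri87,Jim}. Drinfeld stated that the first is the associated graded of the second, for the filtration defined by evaluation at a point, and N.~Guay and X.~Ma gave a proof \cite{GM}. S.~Gautam and V.~Toledano Laredo then showed that nothing is lost in this limit: the two algebras have isomorphic completions \cite{GTL1}. They later compared the finite-dimensional representations and their tensor products for numerical values of $q$ \cite{GTL2,GTL3}. These results rest on the current presentations of the two algebras.

For models with a boundary \cite{Che,Skl}, Hopf algebras are replaced by coideal subalgebras. On the rational side these are the twisted Yangians. They were found for classical types in the RTT presentation \cite{Ols,MR,GR}, and for all symmetric pairs in terms of the Drinfeld J generators \cite{DMS,Mac}. S.~Belliard and N.~Cramp\'e \cite{BC} and S.~Belliard and V.~Regelskis \cite{BR} described them as homogeneous quantizations of Lie coideals; see also the recent classification \cite{Lu2}. On the trigonometric side they are the quantum symmetric pairs of G.~Letzter and S.~Kolb \cite{Let,Kol}, also called affine $\imath$quantum groups. These are labelled by affine Satake diagrams, include the $q$-Onsager algebra \cite{Bas}, and are the source of trigonometric $K$-matrices \cite{AV,ALPV}.

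The link between the two sides is known in special cases. P.~Conner and N.~Guay obtained Olshanskii's twisted Yangians by degeneration in the RTT presentation \cite{CG}; see \cite{CGM} for type AIII. K.~Lu, W.~Wang and W.~Zhang degenerated the current presentations of split affine $\imath$quantum groups \cite{LWZ}, and K.~Lu and W.~Zhang treated quasi-split types \cite{LZ}. The coideal structures of the resulting algebras were studied in \cite{Lu1,HL}. Each of these degenerations uses an RTT or a current presentation, which is not available for a general Satake diagram, and each concerns the associated graded algebra. To our knowledge, both the degeneration for general Satake diagrams and the boundary analogue of the isomorphism of \cite{GTL1} have remained open.

In this paper we settle both problems for all affine Satake diagrams, untwisted or twisted. The involution attached to such a diagram inverts the spectral parameter. It therefore has two fixed points, and it determines two involutions $\theta_+$ and $\theta_-$ of $\fg$, possibly trivial. Our main results are Theorems~\ref{T:main} and~\ref{T:gr}. They state that the completion of the coideal subalgebra at the two fixed points and at $m$ further pairs of points is the completion of
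\[
Y(\fg,\theta_+)^{\tw}\ot Y(\fg,\theta_-)^{\tw}\ot Y(\fg)^{\ot m}.
\]
The isomorphism extends to the ambient Hopf algebras and respects the co-actions up to a twist.

Our method comes from \cite[Sections~7.3 and~7.4]{BR}. There the coideal property is shown to determine the lowest generators of a twisted Yangian up to primitive elements. We apply this idea at every order in $\hbar$, to subalgebras that are not graded and are coideals only up to a twist. Infinitely many primitive corrections now appear, one for each change of the spectral parameter. We show that the pole of the classical $r$-matrix excludes all of them except the shifts. The closure relations of the twisted Yangians are never needed. The treatment of the ambient algebra follows Drinfeld's rigidity argument for quasi-Hopf algebras \cite{Dri90,SS}. In finite type, rigidity was used to compare two quantizations of a symmetric pair in \cite{DNTY}.

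As an application we describe the representations of affine $\imath$quantum groups that are free of finite rank over $\CC[[\hbar]]$, and we construct irreducible ones from pairs of twisted Yangian modules (Theorem~\ref{T:rep}). All our statements are formal in $\hbar$. We do not give closed formulas for the isomorphism, and we do not treat numerical $q$.

The plan is the following. Section~\ref{S:2} describes involutions of loop algebras near finitely many points. Section~\ref{S:3} recalls the Drinfeld J generators of Yangians and twisted Yangians. The main results are stated in Section~\ref{S:4} and illustrated in Section~\ref{S:5}. All proofs are collected in Section~\ref{S:6}.

\section{Definitions and preliminaries}\label{S:2}

\subsection{Loop Lie algebra}

Let $\fg$ be a finite-dimensional simple complex Lie algebra with a fixed non-zero invariant form and Casimir tensor $\Omega$. Let $\nu$ be a diagram automorphism of $\fg$ of order $\ell\in\{1,2,3\}$. The loop algebra $L$ consists of all $x\in\fg[z,z^{-1}]$ with $x(e^{2\pi i/\ell}z)=\nu x(z)$. It is a finitely generated module over $\CC[t,t^{-1}]$, where $t=z^\ell$.

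An involution $\Theta$ of $L$ is of the \emph{second kind} if $\Theta(tx)=\lambda t^{-1}\Theta(x)$ for a constant $\lambda$. We rescale $z$ so that $\lambda=1$, and we put $\cK=L^\Theta$.

Fix a non-empty finite set $S\subset\CC^\times$ stable under $s\mapsto s^{-1}$. Set
\[
L_n=\prod_{s\in S}(t-s)^nL,\qquad \cK_n=\cK\cap L_n,\qquad \fs=\bigoplus_{s\in S}\fg_s,
\]
where each $\fg_s$ is a copy of $\fg$. Choose $\ell$-th roots $z_s$ of the points $s$. The substitutions $z=z_se^u$ give an isomorphism
\begin{equation}\label{loc}
\varprojlim L/L_n\cong\fs[[u]].
\end{equation}
Here $\Theta(ux)=-u\Theta(x)$, and $\Theta$ induces an involution $\theta$ of $\fs$, which preserves the form.

Let $\Theta_0x(u)=\theta x(-u)$. The automorphism $\Theta\Theta_0$ is $\CC[[u]]$-linear and trivial modulo $u$. So it equals $\exp(\ad\xi)$ with $\xi\in u\fs[[u]]$, and $\Theta_0\xi=-\xi$. It follows that $\Theta=\exp(\ad\xi/2)\Theta_0\exp(-\ad\xi/2)$. We correct \eqref{loc} by this inner automorphism and assume from now on that $\Theta=\Theta_0$ on $\fs[[u]]$.

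\subsection{Symmetric pair decomposition}\label{S:blocks}

Write $\fs=\fh\oplus\fm$ for the decomposition into the $+1$ and $-1$ eigenspaces of $\theta$, and let $\fz$ be the centre of $\fh$. The half-loop Lie algebra $\fa=\fs[u]$ is graded by powers of $u$. Its decomposition under $\Theta$ is
\[
\fa=\fk\oplus\fp,\qquad \fk=(\fh\oplus\fm u)[u^2],\qquad \fp=(\fm\oplus\fh u)[u^2].
\]
All these spaces are direct sums of \emph{blocks}, one for each orbit $\{s,s^{-1}\}$. There are three kinds of blocks; see \cite{Hel} for the facts quoted.
\begin{enumerate}
\item[(I)] $s=\pm1$ and $\theta\ne\id$ on $\fg_s$. Then $[\fm,\fm]=\fh$ and $[\fh,\fm]=\fm$. Either $\fz=0$ and $\fm$ is a simple $\fh$-module, or $\dim\fz=1$ and $\fm$ is a sum of two simple modules with opposite non-zero $\fz$-weights. The second case is called Hermitian. In both cases $\End_\fh\fm=\CC\,\id\oplus\ad\fz$. Moreover $\Hom_\fh(\fm,\fh)=0$, since otherwise $\fg$ would be a sum of two copies of $\fh$.
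\item[(II)] $s=\pm1$ and $\theta=\id$ on $\fg_s$. Then $\fk=\fg_s[u^2]$.
\item[(III)] $s\ne\pm1$. We identify $\fg_s$ with $\fg_{s^{-1}}$ by $\theta$. Then $\fk$ consists of the pairs $(x(u),x(-u))$ with $x\in\fg[u]$.
\end{enumerate}
We write $\theta_\pm$ for the restriction of $\theta$ to $\fg_{\pm1}$. Let $\fn\subset\fk$ be the sum of the spaces $\fm u$ over the blocks (I) and (III) and of the spaces $\fg_su^2$ over the blocks (II). Then $\fh\oplus\fn$ generates $\fk$, and $[\fh,\fn]=\fn$.

\subsection{Lie bi-algebra structures}

A dot denotes the adjoint action on tensor products. The rational cocommutator on $\fa$ is
\[
\delta(x)=x\cdot r,\qquad r=\sum_{s\in S}\frac{\Omega_s}{u_1-u_2}.
\]
Let $v=(v_s(u)\partial_u)_{s\in S}$ be a derivation of $\fa$, where $v_s(u)\partial_u$ acts on $\fg_s[u]$. The variation of $\delta$ along $v$ is
\begin{equation}\label{dv}
\begin{gathered}
\delta_v(x):=(v\ot1+1\ot v)\delta(x)-\delta(vx)=x\cdot r_v,\\
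r_v=-\sum_{s\in S}\frac{v_s(u_1)-v_s(u_2)}{(u_1-u_2)^2}\,\Omega_s .
\end{gathered}
\end{equation}

The standard cocommutator $\delta_L$ of $L$ is given by a trigonometric $r$-matrix \cite{BD,Dri87}. This is a rational function of $z_1/z_2$ whose poles in $\CC^\times$ are simple and lie at the $\ell$-th roots of unity. Its residue at $1$ is a non-zero multiple of $\Omega$, which we normalize to be $\Omega$. Under \eqref{loc} it differs from $r$ by a power series in $u_1,u_2$. Hence
\begin{equation}\label{cob}
\delta_L-\delta\ \text{ is the coboundary of an element of }(\fs\ot\fs)[[u_1,u_2]].
\end{equation}

\section{Yangians and twisted Yangians in Drinfeld J generators}\label{S:3}

\subsection{Yangians}

The Yangian $Y(\fg)$ is a graded Hopf algebra over $\CC[\hbar]$, with $\deg\hbar=1$. It is generated by the elements $x\in\fg$ of degree $0$ and $J(x)$ of degree $1$, where $J$ is linear and $[x,J(y)]=J([x,y])$. With the notation $\square w=w\ot1+1\ot w$, the coproduct is
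\[
\Delta(x)=\square x,\qquad \Delta(J(x))=\square J(x)+\tfrac12\hbar[x\ot1,\Omega].
\]
The Yangian is free over $\CC[\hbar]$, and $Y(\fg)/\hbar Y(\fg)=U(\fg[u])$ with $J(x)\mapsto xu$ \cite{Dri85,Lev}. It has an algebra automorphism $\omega$ with $\omega(x)=x$ and $\omega(J(x))=-J(x)$.

We put $Y=Y(\fg)^{\ot S}$, which quantizes $(\fa,\delta)$. A hat denotes completion with respect to the degree, and $\hot$ denotes the completed tensor product. For any $\lambda_s\in\hbar\CC[[\hbar]]$, the \emph{shift}
\[
x\mapsto x,\qquad J(x)\mapsto J(x)+\lambda_sx\qquad(x\in\fg_s)
\]
is an automorphism of the filtered Hopf algebra $\wh Y$.

\subsection{Twisted Yangians}

Let $\Omega_\fh$ and $C_\fh$ be the Casimir tensor and the Casimir element of $\fh$ for the restricted form. For a block (II), let $\{e_i\}$ and $\{e^i\}$ be dual bases of $\fg_s$, and let $\mathfrak c_\fg$ be the eigenvalue of the Casimir element in the adjoint representation. For $c\in\fz[[\hbar]]$ define a linear map $b_c\colon\fh\oplus\fn\to\wh Y$ by
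\begin{align*}
b_c(x)&=x &&(x\in\fh),\\
b_c(yu)&=J(y)+\tfrac14\hbar[y,C_\fh]+\hbar[c,y] &&(y\in\fm),\\
b_c(xu^2)&=\mathfrak c_\fg^{-1}\sum_i[J([x,e_i]),J(e^i)]+\tfrac14\hbar[J(x),C_\fh] &&(x\in\fg_s,\ \text{block (II)}).
\end{align*}
For $c=0$ these are the generators of \cite{DMS,BR}. The map $b_c$ is $\fh$-equivariant, and $b_c(y)\equiv y$ modulo $\hbar$. The computations in \cite[Sections~7.3 and~7.4]{BR} give
\begin{gather}
\Delta(b_c(yu))=\square b_c(yu)+\hbar[y\ot1,\Omega_\fh]\qquad(y\in\fm),\label{co1}\\
\Delta(b_c(y))\in\square b_c(y)+\hbar\,Y\ot U(\fh)\qquad(y\in\fh\oplus\fn).\label{co2}
\end{gather}

\begin{Definition}
For $c\in\fz$, let $Y^{\tw}_c\subset Y$ be the graded $\CC[\hbar]$-subalgebra generated by the image of $b_c$. For $c\in\fz[[\hbar]]$, let $\wh Y^{\tw}_c\subset\wh Y$ be the closed $\CC[[\hbar]]$-subalgebra generated by the image of $b_c$.
\end{Definition}

These are left coideal subalgebras, and they are tensor products over the blocks. For $c=0$, a block (I) or (II) gives the twisted Yangian $Y(\fg,\theta_\pm)^{\tw}$. For a block (III) and $y=(x,-x)$ we have
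\[
b_0(yu)=J(x)\ot1-1\ot J(x)+\tfrac12\hbar[x\ot1,\Omega].
\]
So such a block gives the copy $(\id\ot\omega)\Delta(Y(\fg))$ of the Yangian.

\section{Completions of quantum affine symmetric pairs}\label{S:4}

\subsection{Quantum loop algebras and their coideals}

Let $U$ be the quantum loop algebra of $L$ over $\CC[[\hbar]]$, with the Drinfeld--Jimbo coproduct $\Delta_U$. We scale $\hbar$ so that $U$ quantizes $(L,\delta_L)$. Let $\cJ$ be the kernel of the bi-algebra map
\[
U\to U/\hbar U=U(L)\to U(L/L_1)=U(\fs).
\]
Note that $\hbar\in\cJ$. The completion $\wh U_S=\varprojlim U/\cJ^n$ is a filtered bi-algebra.

\begin{Proposition}\label{P:flat}
For all $n\ge1$ we have $\cJ^n\cap\hbar U=\hbar\cJ^{n-1}$.
\end{Proposition}

For $\ell=1$ and $S=\{1\}$ this follows from \cite{GM,GTL1}. The general case is proved in Section~\ref{S:flat}. By \eqref{loc}, both $\wh U_S$ and $\wh Y$ reduce modulo $\hbar$ to the degree completion of $U(\fa)$.

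\begin{Definition}\label{D:B}
A \emph{coideal quantization} of $\cK$ is an $\hbar$-adically closed $\CC[[\hbar]]$-subalgebra $B\subset U$ such that
\[
\Delta_U(B)\subset U\hot B,\qquad B\cap\hbar U=\hbar B,\qquad B/\hbar B=U(\cK).
\]
We write $\wh B_S$ for the closure of the image of $B$ in $\wh U_S$.
\end{Definition}

Affine $\imath$quantum groups are of this form. Indeed, a Satake diagram of affine type defines an involution of the second kind of the derived affine Lie algebra. By \cite[Theorem~10.8]{Kol}, the algebra $B_{\mathbf c,\mathbf s}$ with specializable parameters specializes at $q=1$ to the enveloping algebra of the fixed subalgebra. The involution changes the sign of the central element, so the fixed subalgebra maps isomorphically onto $\cK$. Hence the closed span in $U$ of the integral form of $B_{\mathbf c,\mathbf s}$ satisfies Definition~\ref{D:B}. Our coproduct is opposite to that of \cite{Kol}, so that the coideal is a left one.

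\subsection{Main results}

In the next three theorems $B$ is any coideal quantization of $\cK$.

\begin{Theorem}\label{T:main}
There exist $c\in\fz[[\hbar]]$, an isomorphism $\varphi\colon\wh U_S\to\wh Y$ of filtered $\CC[[\hbar]]$-algebras equal to the identity modulo $\hbar$, and $F\in1+\hbar\,\wh Y\hot\wh Y^{\tw}_c$, such that
\begin{gather}
\varphi(\wh B_S)=\wh Y_c^{\tw},\nonumber\\
(\varphi\ot\varphi)\Delta_U(x)=F\,\Delta(\varphi(x))\,F^{-1}\qquad(x\in\wh U_S).\label{twist}
\end{gather}
The element $F$ satisfies $(F\ot1)(\Delta\ot\id)(F)=(1\ot F)(\id\ot\Delta)(F)$.
\end{Theorem}

Since the second leg of $F$ lies in $\wh Y_c^{\tw}$, the twist acts on the tensor product of a $\wh Y$-module with a $\wh Y^{\tw}_c$-module. Thus $\varphi$ identifies the two module categories.

\begin{Theorem}\label{T:gr}
Filter $U$ by the powers of $\cJ$, and $B$ by the ideals $B\cap\cJ^n$.
\begin{enumerate}
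\item The map $\gr\varphi$ is an isomorphism of graded Hopf algebras $\gr U\to Y$, and it sends $\gr B$ onto $Y^{\tw}_{c(0)}$.
\item The filtered algebras $\wh Y^{\tw}_{c'}$, $c'\in\fz[[\hbar]]$, are all isomorphic.
\end{enumerate}
In particular, for $S=\{1\}$ we have $\gr B\cong Y(\fg,\theta_+)^{\tw}$. For $S=\{1,-1,s_1^{\pm1},\dots,s_m^{\pm1}\}$, the algebra $\wh B_S$ is isomorphic to the degree completion of
\begin{equation}\label{prod}
Y(\fg,\theta_+)^{\tw}\ot Y(\fg,\theta_-)^{\tw}\ot Y(\fg)^{\ot m}.
\end{equation}
\end{Theorem}

We say that a module has \emph{finite rank} if it is free of finite rank over $\CC[[\hbar]]$.

\begin{Theorem}\label{T:rep}
\begin{enumerate}
\item Every $B$-module of finite rank extends to a continuous $\wh B_S$-module for some $S\supset\{1,-1\}$. For fixed $S$, the $B$-modules that extend form a full subcategory, equivalent to that of continuous modules of finite rank over the completion of \eqref{prod}.
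\item Let $V_+,V_-,V_1,\dots,V_m$ be finite-dimensional simple modules over the factors of \eqref{prod}, specialized at $\hbar=1$. Then $(V_+\ot V_-\ot V_1\ot\cdots\ot V_m)[[\hbar]]$ is a $B$-module that becomes absolutely simple over $\CC((\hbar))$. For fixed $S$, non-isomorphic tuples give modules that remain non-isomorphic over $\CC((\hbar))$.
\end{enumerate}
\end{Theorem}

\section{Coideal subalgebras for $\mathfrak{sl}_2$ and $\mathfrak{sl}_3$}\label{S:5}

Every involution of the second kind is conjugate to one given by a Satake diagram \cite[Theorem~2.7]{Kol}. Conjugation does not change the unordered pair of conjugacy classes of $\theta_+$ and $\theta_-$. We may therefore read off this pair from any convenient representative.

\begin{Example}
Let $L=\mathfrak{sl}_2[z,z^{-1}]$ and $\Theta x(z)=-x(z^{-1})^{\mathsf T}$. Then $B$ is the $q$-Onsager algebra, and both $\theta_\pm$ have the fixed subalgebra $\mathfrak{so}_2$. The completion of $B$ at $S=\{1,-1\}$ is thus a completed tensor square of the twisted Yangian of $(\mathfrak{sl}_2,\mathfrak{so}_2)$. Each factor has a one-parameter family of characters. This agrees with the two-parameter family of characters of the $q$-Onsager algebra.
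\end{Example}

\begin{Example}
Let $L=\mathfrak{sl}_3[z,z^{-1}]$ and $D(z)=\operatorname{diag}(z,1,1)$. We have the following involutions.
\[
\begin{array}{l|cc}
\Theta x(z)&\fg^{\theta_+}&\fg^{\theta_-}\\ \hline
x(z^{-1})&\mathfrak{sl}_3&\mathfrak{sl}_3\\
D(z)x(z^{-1})D(z)^{-1}&\mathfrak{sl}_3&\mathfrak{gl}_2\\
D(-1)x(z^{-1})D(-1)&\mathfrak{gl}_2&\mathfrak{gl}_2\\
-x(z^{-1})^{\mathsf T}&\mathfrak{so}_3&\mathfrak{so}_3
\end{array}
\]
The twisted Yangians that occur are the three algebras of \cite[Section~6]{BR}. In the second row one affine $\imath$quantum group degenerates to two different twisted Yangians.
\end{Example}

\begin{Remark}
For any involution $\theta$ of $\fg$, the formula $\Theta x(z)=\theta x(z^{-1})$ gives $\theta_+=\theta_-=\theta$. So every twisted Yangian is the degeneration of an affine $\imath$quantum group. This includes the exceptional pairs that are not quasi-split, such as $(F_4,B_4)$ and $(E_8,E_7+A_1)$.
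\end{Remark}

\section{Proofs}\label{S:6}

Throughout this section $A=U(\fa)$ and $A_\fk=U(\fk)$, graded by powers of $u$. We identify $A$ with the symmetric algebra $S(\fa)=S(\fk)\ot S(\fp)$ by symmetrization. This is an isomorphism of coalgebras and of $\fa$-modules. It identifies $M=A/A_\fk$ with the ideal generated by $\fp$.

Let $\pr\colon A\to\fa$ and $\pr_\fp\colon A\to\fp$ be the projections. Let $\Alt\colon A^{\ot j}\to\Lambda^j\fa$ be $\pr^{\ot j}$ followed by the antisymmetrizer. We write $\partial$ for the Chevalley--Eilenberg differential and $d$ for the cobar differential on $A^{\ot\bullet}$. In particular $dw=\Delta(w)-\square w$ for $w\in A$.

\subsection{Auxiliary lemmas}

\begin{Lemma}\label{L:1}
\begin{enumerate}
\item For $j\ge1$, the space $\fs^{\ot j}\ot\CC(u_1,\dots,u_j)$ has no non-zero $\fk$-invariants. Hence the $\fk$-invariants in $\wh A^{\hot j}$ are scalars, and those in $\wh A\hot\wh M$ are zero.
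\item There are $\fa$-equivariant maps $h\colon A^{\ot j}\to A^{\ot(j-1)}$ of degree $0$ with $\id-\Alt=dh+hd$. For $j=1$ this reads $\id-\pr=hd$.
\item There is a $\fk$-equivariant map $\pi\colon A\ot M\to M$ of degree $0$ with $\pi d=\id-\pr_\fp$ on $M$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Choose non-zero points $u_i$ with $u_i\ne\pm u_{i'}$ for $i\ne i'$. Evaluation at these points maps $\fk$ onto $\fs^{\oplus j}$, and $\fs^{\oplus j}$ has no invariants in $\fs^{\ot j}$. The homogeneous components of an invariant are invariant. Finally, $A^{\ot j}$ and $A\ot M$ are sums of direct summands of tensor powers of $\fa$, and the zeroth power does not occur in $A\ot M$.

(2) The cobar complex of $S(V)$ has cohomology $\Lambda^\bullet V$ \cite{Dri90}. It is a complex of sums of polynomial functors of $V$. In characteristic $0$ these are semisimple, so there is a homotopy that is natural in $V$. Take $V=\fa$.

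(3) The map $d$ descends to $M\to A\ot M$. Compose it with the multiplication $A\ot M\to M$ of $S(\fa)$. On $S^i(\fk)\ot S^j(\fp)$, $j\ge1$, the composite is the scalar $2^i(2^j-1)-1$. This vanishes only for $(i,j)=(0,1)$. Rescaling the components gives $\pi$.
\end{proof}

We use the following results of Garland and Lepowsky \cite{GL}. The $j$-th homology of the nilradical of a standard parabolic subalgebra of an affine Lie algebra is a sum of simple modules over the Levi factor, with highest weights $w\rho-\rho$ for certain $w$ of length $j$. In particular, the Casimir element of $\fg$ acts on the part of degree $n$ of $H_\bullet(u\fg[u])$ by $n\mathfrak c_\fg$.

\begin{Lemma}\label{L:2}
\begin{enumerate}
\item $H^2(\fa,\wh\fa)=0$.
\item Every homogeneous $1$-cocycle $\kappa\colon\fa\to\Lambda^2\fa$ is cohomologous to $\delta_v$ for a homogeneous $v$ with all $v_s(0)=0$.
\item For a Hermitian block, $H^2(\fk,\CC)=0$.
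\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Filter $\wh\fa$ by powers of $u$. By successive approximation it suffices to show $H^2(\fa,\fs)=0$, where $u\fa$ acts trivially on $\fs$. By the Hochschild--Serre sequence and Whitehead's lemmas, this group is $\Hom_\fs(H_2(u\fa),\fs)$. The module $H_2(u\fa)$ is the sum of the modules $H_2(u\fg_s[u])$ and of modules $\fg_s\ot\fg_{s'}$ with $s\ne s'$. The former live in degrees at least $2$, so their Casimir eigenvalues differ from $\mathfrak c_\fg$. Hence no summand of $\fs$ occurs.

(2) After subtracting a coboundary, $\kappa$ vanishes on $\fs$ and so is $\fs$-equivariant. It is determined by its restriction to $\fs u$, and it maps $\fg_su$ into $(\fg_s\ot\fg_s)[u_1,u_2]$.

Evaluate at $(u_1,u_2)=(p_1,p_2)$ with $p_1\ne p_2$. We obtain a cocycle of $\fg[u]$ with values in $\fg\ot\fg$. The ideal $\mathfrak i=(u-p_1)(u-p_2)\fg[u]$ acts trivially on this module, and $\fg[u]/\mathfrak i=\fg\oplus\fg$. The module $\mathfrak i/[\mathfrak i,\mathfrak i]$ is the adjoint module of $\fg\oplus\fg$, which has no non-zero map to $\fg\ot\fg$. By inflation--restriction, our cocycle is a coboundary. Since it vanishes on $\fg$, it is the coboundary of a multiple of $\Omega$. Therefore
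\[
\kappa(xu)=f_s(u_1,u_2)\,[x\ot1,\Omega_s]\qquad(x\in\fg_s)
\]
for symmetric polynomials $f_s$.

Coboundaries allow us to change $f_s$ by any symmetric multiple of $u_1-u_2$. So the class of $\kappa$ depends only on the polynomials $f_s(u,u)$. By \eqref{dv}, the cocycle $\delta_v$ has $f_s(u,u)=-v_s'(u)$. This proves (2).

(3) Let $\fk_+$ be the part of $\fk$ of positive degree. Then $H^\bullet(\fk)=H^\bullet(\fh)\ot H^\bullet(\fk_+)^\fh$, and $H^2(\fh)=0$ because $\dim\fz=1$. The algebra $\fk_+$ is the nilradical of a standard parabolic subalgebra of the untwisted affine algebra of $\fg$. A non-zero $\fh$-invariant in $H_1(\fk_+)$ or $H_2(\fk_+)$ would make $w\rho-\rho$ a non-zero multiple of the null root. This contradicts $(w\rho,w\rho)=(\rho,\rho)$.
\end{proof}

\subsection{A proof of Proposition \ref{P:flat}}\label{S:flat}

Let $\cJ_0\subset U(L)$ be the image of $\cJ$. It is generated by $L_1$, and $[L_1,L_n]=L_{n+1}$. By the Poincar\'e--Birkhoff--Witt (PBW) theorem, $\cJ_0^n$ is spanned by the products $x_1\cdots x_j$ with $x_i\in L_{n_i}$ and $\sum n_i\ge n$. The associated graded algebra is $A$.

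We need a $U$-module $V$ of finite rank such that $V/\hbar V$ is a non-trivial evaluation module.

For $\ell=1$, take a non-trivial finite-dimensional module over the Yangian at $\hbar=1$, and let elements of degree $n$ act with the extra factor $\hbar^n$. Pull it back along the homomorphism $U\to\wh{Y(\fg)}$ of \cite{GTL1}, which is given by $z\mapsto e^u$ modulo $\hbar$.

For $\ell>1$, take the first fundamental module. It has rank $N+1$, $2N$, $27$ or $8$ in types $A_N^{(2)}$, $D_N^{(2)}$ ($N\ge4$), $E_6^{(2)}$ or $D_4^{(3)}$. The Chevalley generators act on it by matrices that are regular at $q=1$ \cite{Jim,DM}. Its rank is the least dimension of a non-trivial $\fg$-module, and simple finite-dimensional $L$-modules are tensor products of evaluation modules \cite{NSS}. So $V/\hbar V$ is an evaluation module.

Twist $V$ by the automorphisms of $U$ that rescale $z$. This gives modules $V_s(u)$ over $\CC[[\hbar,u]]$, which reduce modulo $\hbar$ to evaluation at $z=z_se^u$. Let $\mathcal F^n$ be the set of $x\in U$ that act on every product
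\[
V_{s_1}(u_1)\ot\cdots\ot V_{s_j}(u_j),\qquad j\ge0,\quad s_i\in S,
\]
by matrices with entries in the $n$-th power of the ideal $(\hbar,u_1,\dots,u_j)$. Then $\cJ^n\subset\mathcal F^n$. Moreover, $\hbar x\in\mathcal F^n$ implies $x\in\mathcal F^{n-1}$. It therefore suffices to prove $\mathcal F^n=\cJ^n$.

The algebra $A$ acts faithfully on the family of tensor products of the evaluation modules, with the $u_i$ as variables. Indeed, if $w\in A$ has PBW degree $j$, then $(\id-\varepsilon)^{\ot j}\Delta^{(j)}(w)\in\fa^{\ot j}$ is a non-zero multiple of its symbol, and this acts non-trivially on some product. It follows that any $x\in\mathcal F^n$ reduces modulo $\hbar$ to an element of $\cJ_0^n$. So $x=x'+\hbar x''$ with $x'\in\cJ^n$, and then $x''\in\mathcal F^{n-1}$. Induction on $n$ gives $x\in\cJ^n$. \qed

\subsection{The quantum loop algebra up to a twist}

\begin{Proposition}\label{P:amb}
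There exist an isomorphism $\varphi\colon\wh U_S\to\wh Y$ of filtered algebras, equal to the identity modulo $\hbar$, and $F\in1+\hbar\wh Y\hot\wh Y$ satisfying \eqref{twist}.
\end{Proposition}

\begin{proof}
By Proposition~\ref{P:flat} we may identify both $\wh U_S$ and $\wh Y$ with $\wh A[[\hbar]]$ as filtered modules, preserving the unit. For a filtered map, the coefficient of $\hbar^a$ is a sum of homogeneous maps of degrees at least $-a$. The differentials $\partial$, $d$ and the maps $h$ preserve degrees. So all changes of identification made below can be chosen filtered.

We modify the product $m'$ and the coproduct $\Delta'$ of $\wh U_S$ in two ways. We may change the identification, and we may conjugate $\Delta'$ by an invertible element. Assume that for some $a\ge1$:
\begin{itemize}
\item $m'$ and $\Delta'$ agree with the product and coproduct of $\wh Y$ modulo $\hbar^a$;
\item $(\Delta'\ot\id)\Delta'$ and $(\id\ot\Delta')\Delta'$ are conjugate by an element $\Phi\equiv1$ modulo $\hbar^a$.
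\end{itemize}
This is true for $a=1$. Let $\mu$, $\gamma$ and $\phi$ be the coefficients of $\hbar^a$ in the differences of the products, in the difference of the coproducts and in $\Phi$, respectively. Then $\mu$ is a Hochschild $2$-cocycle. Put $\bar\mu(x,y)=\mu(x,y)-\mu(y,x)$ for $x,y\in\fa$. Multiplicativity of $\Delta'$ and the property of $\Phi$ give, up to signs that play no role,
\begin{equation}\label{GS}
d\bar\mu=\partial(\gamma|_\fa),\qquad d(\gamma|_\fa)=\partial\phi.
\end{equation}
Since $\Alt d=0$, the map $\kappa=2\Alt\gamma|_\fa$ is a $1$-cocycle.

\emph{Step 1.} We make $\kappa$ a coboundary. For $a=1$ we have $\kappa=\delta_L-\delta$, so this holds by \eqref{cob}. Let $a\ge2$. By Lemma~\ref{L:2}(2) there is $v$, with $v_s\in u\CC[[u]]$, such that $\kappa+\delta_v$ is a coboundary. Extend $v$ to a derivation of $\wh A$. It is also a coderivation. Hence transport of structure along $\exp(\hbar^{a-1}v)$ changes nothing modulo $\hbar^a$. It adds $\delta_v$ to $\kappa$.

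\emph{Step 2.} We remove $\mu$. By Lemma~\ref{L:1}(2) and \eqref{GS}, the cocycle $\bar\mu=\pr\bar\mu+hd\bar\mu$ is cohomologous to $\pr\bar\mu$. By Lemma~\ref{L:2}(1) it is a coboundary. Antisymmetrization identifies the Hochschild cohomology of $A$ with the Lie algebra cohomology of $\fa$. So $\mu$ is removed by a change of identification $\id+\hbar^a\beta$ with $\beta(1)=0$. This alters $\gamma|_\fa$ by $\pm d\beta$ and does not alter $\kappa$.

\emph{Step 3.} We remove $\gamma$. It is now a derivation, so it is determined by the cocycle $\gamma|_\fa$. By Lemma~\ref{L:1}(2) and \eqref{GS},
\[
\gamma|_\fa=\tfrac12\kappa+d(h\gamma|_\fa)+\partial(h\phi).
\]
The cocycle $h\gamma|_\fa$ extends to a derivation $\beta$ of $A$ with values in $\wh A$. A change of identification by $\id\pm\hbar^a\beta$ removes the middle term and keeps $\mu=0$. The other two terms form a coboundary $\partial f$. It is removed by conjugating $\Delta'$ with $1\pm\hbar^af$, which changes $\Phi$ only in order $\hbar^a$ and higher.

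Now $\partial\phi=0$, so $\phi$ is a scalar by Lemma~\ref{L:1}(1). Dividing $\Phi$ by a scalar gives our assumption for $a+1$. The changes converge $\hbar$-adically, which yields $\varphi$ and $F$.
\end{proof}

For any pair $(\varphi,F)$ satisfying \eqref{twist}, the elements $(F\ot1)(\Delta\ot\id)(F)$ and $(1\ot F)(\id\ot\Delta)(F)$ conjugate $\Delta^{(3)}$ to the same map. Their ratio thus centralizes $\Delta^{(3)}(\wh Y)$, and it is a scalar by Lemma~\ref{L:1}(1). Applying $\varepsilon^{\ot3}$ shows that the scalar is $1$. This proves the last assertion of Theorem~\ref{T:main}.

\subsection{The closure of the coideal}

\begin{Lemma}\label{L:cl}
Suppose that $S\supset\{1,-1\}$, and put $\cI=B\cap\cJ$.
\begin{enumerate}
\item For every $m$ there is $N$ with $B\cap\cJ^N\subset\cI^m$.
\item $\wh B_S$ is a direct summand of the topological $\CC[[\hbar]]$-module $\wh U_S$, and its reduction modulo $\hbar$ is $\wh A_\fk$.
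\end{enumerate}
\end{Lemma}

\begin{proof}
We first show that $\cK_{2m}$ lies in the $m$-th term of the lower central series of $\cK_1$. Both are submodules of $\cK$, which is finitely generated over $R=\CC[t+t^{-1}]$. So we may check the inclusion after completing at each maximal ideal of $R$. Outside $S$ we have $t\ne\pm1$, and the completion of $\cK_1$ is the perfect Lie algebra $\fg[[u]]$. For blocks (I) and (III), the $m$-th term is the part of $\wh\fk$ of degree at least $m$. For a block (II), it is the part of degree at least $2m$. This proves the inclusion.

Let $\cI_0\subset U(\cK)$ be the ideal generated by $\cK_1$. It is the image of $\cI$. We have just seen that $\cK_n\subset\cI_0^{\lceil n/3\rceil}$. The decomposition of $L$ under $\Theta$ is compatible with the $L_n$, so the PBW theorem gives $U(\cK)\cap\cJ_0^{3m}\subset\cI_0^m$. Thus
\begin{equation}\label{lift}
\text{every element of }U(\cK)\cap\cJ_0^{3m}\text{ lifts to }\cI^m.
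\end{equation}

Let $b\in B\cap\cJ^{3k}$. By \eqref{lift} we can write $b=b'+\hbar b''$ with $b'\in\cI^k$ and $b''\in B$. Proposition~\ref{P:flat} gives $b''\in\cJ^{k-1}$. Since $\hbar\in\cI$, assertion (1) follows by induction on $m$.

Suppose that $b_n\in B$ converge to an element of $\hbar\wh U_S$. By \eqref{lift}, $b_n=b_n'+\hbar b_n''$ with $b'_n,b''_n\in B$ and $b_n'\to0$. The $b_n''$ converge by Proposition~\ref{P:flat}. Hence $\wh B_S\cap\hbar\wh U_S=\hbar\wh B_S$.

The closure of $U(\cK)$ in $\wh A$ is $\wh A_\fk$. By \eqref{lift}, a homogeneous element of $A_\fk$ of degree at least $3m$ lifts to the closure of $\cI^m$. Lifting a homogeneous basis gives a continuous section $\wh A_\fk\to\wh B_S$. Extend it by a filtered lifting of a graded complement of $A_\fk$ in $A$. We obtain a continuous map $\wh A[[\hbar]]\to\wh U_S$ equal to the identity modulo $\hbar$. It has a continuous inverse, given by a geometric series, and it sends $\wh A_\fk[[\hbar]]$ onto $\wh B_S$. This proves (2).
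\end{proof}

\subsection{A proof of Theorem \ref{T:main}}\label{S:main}

Assume first that $S\supset\{1,-1\}$. Take $\varphi$ and $F$ from Proposition~\ref{P:amb}, and put $T=\varphi(\wh B_S)$. By Lemma~\ref{L:cl}, $\wh Y\hot T$ is a direct summand of $\wh Y\hot\wh Y$ with reduction $\wh A\hot\wh A_\fk$.

Consider the following statement, for $a\ge1$.

\smallskip
\noindent$(\mathrm P_a)$ \emph{There are $c\in\fz[[\hbar]]$, a linear map $b\colon\fh\oplus\fn\to T$ with $b\equiv b_c$ modulo $\hbar^a$, and $\Psi\in1+\hbar^a\wh Y\hot\wh Y$, such that}
\begin{equation}\label{qc}
\Psi\,\Delta(T)\,\Psi^{-1}\subset\wh Y\hot T.
\end{equation}
Statement $(\mathrm P_1)$ holds with $c=0$ and $\Psi=F$. We pass from $(\mathrm P_a)$ to $(\mathrm P_{a+1})$ by the following moves, each of which preserves $(\mathrm P_a)$.
\begin{enumerate}
\item[(a)] Conjugate $T$ and $b$ by $g\in1+\hbar^a\wh Y$, and replace $\Psi$ by $(g\ot g)\Psi\Delta(g)^{-1}$.
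\item[(b)] Apply to $T$, $b$ and $\Psi$ a shift with parameters in $\hbar^a\CC$.
\item[(c)] Multiply $\Psi$ on the left by an element of $1+\hbar^a\wh Y\hot T$.
\item[(d)] Add elements of $\hbar^aT$ to the values of $b$, or an element of $\hbar^{a-1}\fz$ to $c$.
\end{enumerate}
Let $\psi\in\wh A\hot\wh M$ be the class of $\hbar^{-a}(\Psi-1)$. Let $\beta\colon\fh\oplus\fn\to\wh M$ be the class of $\hbar^{-a}(b-b_c)$. By (c) and (d), it is enough to make $\psi$ and $\beta$ vanish.

\emph{Step 1: the correction is primitive.} We have $\square b(y)\in\wh Y\hot T$ and $U(\fh)\subset T+\hbar^a\wh Y$. So \eqref{co2} gives
\[
\Delta(b(y))\equiv\hbar^a\,d\beta(y)\pmod{\wh Y\hot T+\hbar^{a+1}\wh Y\hot\wh Y}.
\]
Inserting this in \eqref{qc}, we find
\begin{equation}\label{key}
d\beta(y)=y\cdot\psi\quad\text{in }\wh A\hot\wh M,\qquad y\in\fh\oplus\fn.
\end{equation}
By Lemma~\ref{L:1}(3), $\beta(y)-\pr_\fp\beta(y)=y\cdot\pi(\psi)$. Move (a) with $g=1+\hbar^aw$ replaces $\beta(y)$ by $\beta(y)-y\cdot w$. Taking for $w$ a lift of $\pi(\psi)$, we arrange that $\beta$ has values in $\wh\fp$.

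Then $d\beta=0$, so by \eqref{key} the new $\psi$ is invariant under generators of $\fk$. By Lemma~\ref{L:1}(1), $\psi=0$. In the remaining steps we use move (a) only with $w$ reducing to an element of $\wh\fp$. Such moves keep $\psi=0$.

\emph{Step 2: the correction is a vector field.} For $x\in\fh$ and $y\in\fh\oplus\fn$, the element $[b(x),b(y)]-b([x,y])$ lies in $T\cap\hbar^a\wh Y=\hbar^aT$. Hence
\begin{equation}\label{coc}
\beta([x,y])=[x,\beta(y)]+[\beta(x),y].
\end{equation}
In particular $\beta|_\fh$ is a cocycle. The algebra $\fh$ is reductive and acts semisimply on $\fp$. So after a move (a) we may assume that $\beta$ vanishes on $[\fh,\fh]$ and maps $\fz$ into $\wh\fp^{\,\fh}=u\fz[[u^2]]$.

Let $x\in\fz$, and let $y\in\fm u$ be a $\fz$-weight vector. The component of \eqref{coc} of the same weight as $y$ reads $[\beta(x),y]=0$. Since $\fz$ acts faithfully on $\fm$, we get $\beta(x)=0$. Thus $\beta|_\fh=0$, and $\beta|_\fn$ is $\fh$-equivariant.

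Equivariance and $[\fh,\fn]=\fn$ show that $\beta$ preserves the blocks. We read off its form from Section~\ref{S:blocks}.
\begin{itemize}
\item In a block (I), $\beta(yu)=\sum_{j\ge0}(\lambda_jy+[\zeta_j,y])u^{2j}$ with $\lambda_j\in\CC$ and $\zeta_j\in\fz$. We absorb $\zeta_0$ into $c$. We remove the other $\zeta_j$ by a move (a) with the $\fh$-invariant element $-\sum_{j\ge1}\zeta_ju^{2j-1}\in\wh\fp$. What remains is the action of $\sum_j\lambda_ju^{2j}\partial_u$.
\item In a block (II), $\beta(xu^2)=\sum_{j\ge0}\lambda_jxu^{2j+1}$. This is the action of $\frac12\sum_j\lambda_ju^{2j}\partial_u$.
\item In a block (III), $\beta(xu,-xu)=(f(u)x,-f(-u)x)$ for some $f\in\CC[[u]]$. This is the action of $(f(u)\partial_u,f(-u)\partial_u)$.
\end{itemize}
So $\beta$ is the restriction of a derivation $v=(v_s(u)\partial_u)_s$ that anticommutes with $\Theta$.

\emph{Step 3: the vector field is constant.} Using (c) and (d), we may assume that $\Psi=1+\hbar^{a+1}\Psi'$ and that $b(y)=b_c(y)+\hbar^a\tilde v(y)$, where $\tilde v(y)\in\wh Y$ is a lift of $vy$. Since $v\fh=0$, we now have $U(\fh)\subset T+\hbar^{a+1}\wh Y$. Write $(\Delta-\square)\tilde v(y)=\hbar\eta(y)$. Modulo $\hbar$ we have $\eta(y)-\eta(y)^{\mathrm{op}}=\delta(vy)$.

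We repeat the computation of Step 1 at order $\hbar^{a+1}$. It gives $\eta(y)=y\cdot\Psi'$ in $\wh A\hot\wh M$. Let the subscript $\fp\fp$ denote the image under $\pr_\fp\ot\pr_\fp$. Projecting and antisymmetrizing, we obtain an element $\psi'\in\wh\fp\hot\wh\fp$ with
\[
\delta(vy)_{\fp\fp}=y\cdot\psi',\qquad y\in\fh\oplus\fn.
\]
For these $y$ we have $\delta(y)\in\fp\ot\fh+\fh\ot\fp$. As $v\fh=0$ and $v\fp\subset\wh\fk$, the element $(v\ot1+1\ot v)\delta(y)$ has no $\fp\fp$-component. So \eqref{dv} gives
\[
y\cdot\big((r_v)_{\fp\fp}+\psi'\big)=0,\qquad y\in\fh\oplus\fn.
\]
Here the projection is extended to rational functions as $\frac14(1-\Theta\ot1)(1-1\ot\Theta)$. Apply Lemma~\ref{L:1}(1) to each homogeneous component. We conclude that $(r_v)_{\fp\fp}=-\psi'$, so that $(r_v)_{\fp\fp}$ has no poles.

On the other hand $(\Theta\ot\Theta)r_v=r_v$, whence
\[
(r_v)_{\fp\fp}=\tfrac12\big(r_v-(\Theta\ot1)r_v\big).
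\]
The second term has poles only along $u_1=-u_2$. So the residue along $u_1=u_2$ is $-\frac12\sum_sv_s'(u_2)\Omega_s$. Therefore every $v_s$ is constant.

The shift with parameters $-\hbar^av_s$ equals $\id-\hbar^av$ modulo $\hbar^{a+1}$. Move (b) thus makes $\beta=0$, and we have reached $(\mathrm P_{a+1})$.

\emph{Step 4: passage to the limit.} The automorphisms used in (a) and (b) are filtered, and their composites converge $\hbar$-adically. We compose $\varphi$ with the limit. The parameters $c$ also converge. The new $T$ is closed, so it contains $b_c(\fh\oplus\fn)$.

Choose a homogeneous basis $\{w_i\}$ of $A_\fk$, and write each $w_i$ as a homogeneous polynomial in the generators $\fh\oplus\fn$. Let $w_i^c\in T$ be the same polynomial in the elements $b_c(y)$. By Lemma~\ref{L:cl}(2),
\begin{equation}\label{basis}
\text{the elements }\hbar^jw_i^c\ (j\ge0)\text{ form a topological basis of }T.
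\end{equation}
Hence $T=\wh Y_c^{\tw}$.

Moves (a) and (b) change $F$ by the same rule as $\Psi$. So at every stage $\Psi=PF$ with $P\in1+\hbar\wh Y\hot T$. In the limit $\Psi=1$, and therefore $F\in1+\hbar\wh Y\hot T$.

\emph{Step 5: arbitrary $S$.} Apply the above to $S'=S\cup\{1,-1\}$, and compose $\varphi^{-1}$ with the natural map $\wh U_{S'}\to\wh U_S$. For $s\notin S$, the composite sends $\fg_s$ into $\hbar\wh U_S$. Since $\fg_s$ is perfect, its image is zero. The image of $J(\fg_s)=[\fg_s,J(\fg_s)]$ is then zero too. So the composite factors through the counits of the extra tensor factors.

The induced map $\wh Y\to\wh U_S$ is filtered and equal to the identity modulo $\hbar$. By Proposition~\ref{P:flat} it is a filtered isomorphism. It sends $\wh Y_c^{\tw}$ onto $\wh B_S$, and the image of $F$ has the required properties. The counits send the basis \eqref{basis}, chosen compatibly with the blocks, onto a basis of the same form together with zero. So \eqref{basis} holds for $S$ as well. \qed

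\subsection{A proof of Theorem \ref{T:gr}}

(1) Since $F\equiv1$ modulo $\hbar$, the map $\gr\varphi$ preserves the coproducts. The leading term of $w_i^c$ is $w_i^{c(0)}$. These elements are linearly independent modulo $\hbar$. By \eqref{basis}, the image of $\gr B$ is their $\CC[\hbar]$-span. This span is a subalgebra, and it lies in $Y^{\tw}_{c(0)}$ and contains its generators. So it equals $Y^{\tw}_{c(0)}$. We also see that $Y^{\tw}_{c(0)}$ is free over $\CC[\hbar]$ with reduction $A_\fk$, and the same holds for each of its blocks.

(2) For a Hermitian block, consider a character of $\fk$. The obstructions to deforming it to a $\CC[[\hbar]]$-valued character of the twisted Yangian lie in $H^2(\fk,\CC)$, which vanishes by Lemma~\ref{L:2}(3). At each order the deformation may be changed by any element of $H^1(\fk,\CC)=\fz^*$. On the other blocks we take the counit. Thus for every $\zeta\in\fz[[\hbar]]$ there is a character
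\[
\chi\colon Y^{\tw}_{c(0)}\to\CC[[\hbar]],\qquad \chi(x)=(\zeta,x)\quad(x\in\fh).
\]
These are the counits with a free parameter that appear in \cite{BR}. Since $[\fh,\fn]=\fn$, the character $\chi$ vanishes on $b_{c(0)}(\fn)$.

By \eqref{co1}, the homomorphism $(\id\ot\chi)\Delta$ acts on the generators by
\[
x\mapsto x+(\zeta,x),\qquad b_{c(0)}(y)\mapsto b_{c(0)-\zeta}(y)\qquad(x\in\fh,\ y\in\fn).
\]
It is filtered, and its associated graded map is injective, because it reduces modulo $\hbar$ to an automorphism of $A_\fk$. So it extends to a filtered isomorphism $\wh Y^{\tw}_{c(0)}\to\wh Y^{\tw}_{c(0)-\zeta}$. This proves (2). The last assertions follow by taking $c'=0$ and using the description of the blocks in Section~\ref{S:3}. \qed

\subsection{A proof of Theorem \ref{T:rep}}

(1) Let $V$ be a $B$-module of finite rank, and let $\mathfrak i\subset\cK$ be the annihilator of $V/\hbar V$. We first locate its support, in the spirit of \cite{NSS}. Let $x_1,\dots,x_k$ generate $\cK$ over $R=\CC[t+t^{-1}]$. Since $\mathfrak i$ has finite codimension, there is a non-zero $f\in R$ with all $fx_i\in\mathfrak i$. Then $f[\cK,\cK]\subset\mathfrak i$, because $\mathfrak i$ is an ideal and the bracket is $R$-bilinear. The finitely generated $R$-module $\cK/[\cK,\cK]$ is supported at $t=\pm1$. So $f'\cK\subset\mathfrak i$ for some non-zero $f'\in R$.

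Let $S$ consist of $\pm1$ and the zeros of $f'$. Then $\cK_n\subset\mathfrak i$ for some $n$. The image of $\cK_1$ in $\cK/\cK_n$ is a nilpotent ideal and equals the image of $[\cK,\cK_1]$. It therefore acts by zero on every simple subquotient of $V/\hbar V$. Hence $\cI^mV\subset\hbar V$ for some $m$. By Lemma~\ref{L:cl}(1), the action of $B$ extends continuously to $\wh B_S$. Restriction from $\wh B_S$ to $B$ is fully faithful, because the image of $B$ is dense. Now apply Theorem~\ref{T:gr}.

(2) Put $V=V_+\ot V_-\ot V_1\ot\cdots\ot V_m$. Let an element of \eqref{prod} of degree $n$ act on $V[[\hbar]]$ as $\hbar^n$ times its specialization at $\hbar=1$. This action is continuous, so $V[[\hbar]]$ is a $\wh B_S$-module.

Submodules of $\End(V)[[\hbar]]$ are closed, so $B$ and $\wh B_S$ have the same image in it. By Burnside's theorem this image spans $\End(V)((\hbar))$ over $\CC((\hbar))$. This gives absolute simplicity. For a non-isomorphic tuple with product $V'$, the same argument applied to $V\oplus V'$ shows that the image of $B$ spans $\End(V)((\hbar))\oplus\End(V')((\hbar))$. So the two modules are not isomorphic. \qed

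\end{document}
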